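\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Convention}
\newtheorem*{remarks}{Remarks}
\newtheorem*{outline}{Outline}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\title{The homology of homeomorphism groups\\ of manifolds with arbitrary ends}
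\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thurston and McDuff proved that $B\Homeo(M)^\delta\to B\Homeo(M)$ is acyclic when $M$ is the interior of a compact manifold. We remove the hypothesis on the ends for all $3$-manifolds and all smoothable manifolds of dimension at least five. In contrast, we show that the theorem fails for every surface of infinite type. As applications, a single closed $4$-manifold carries flat topological $S^3$-bundles of every Euler number, and the identity component of the homeomorphism group of every $3$-manifold is boundedly acyclic.
\end{abstract}

\section{Introduction}

\subsection{Tame ends vs.\ arbitrary ends}

Forgetting the flat structure of a bundle with fibre $M$ defines a map
\[
\iota_M\colon B\Homeo(M)^\delta\longrightarrow B\Homeo(M).
\]
Building on work of Mather \cite{Ma}, Thurston \cite{Th} proved that $\iota_M$ is acyclic when $M$ is closed. In particular, the homology of the abstract group $\Homeo(M)$ is determined by the topology of that group. Following Segal \cite{Se}, McDuff \cite{McD} extended the theorem in 1980 to interiors of compact manifolds.

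The collar at infinity matters in this extension, because it allows one to compress $M$ into a compact part of itself. Many familiar manifolds have no such collar: the Whitehead manifold, infinite connected sums of tori, complements of Cantor sets, surfaces of infinite type. To our knowledge it has remained open whether any hypothesis on the ends is needed, and recent accounts such as \cite{FMN} retain it. The answer depends on the dimension.

\begin{thmA}\label{A}
Let $M$ be a smoothable manifold of dimension $3$ or of dimension at least $5$. Then $\iota_M$ is acyclic.
\end{thmA}

\begin{convention}
Manifolds are second countable and need not be connected or orientable. They have no boundary, except that compact manifolds denoted by $W$ or $Q$ may have one. The group $\Homeo(M)$ has the compact-open topology, and $\Homeo_\circ(M)$ is its identity path component. Group homology and bounded cohomology always refer to the discrete group.
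\end{convention}

For surfaces, McDuff's hypothesis is necessary.

\begin{thmA}\label{B}
For a connected surface $S$, the map $\iota_S$ is acyclic if and only if $\pi_1(S)$ is finitely generated. When it is not, $H_1(\Homeo_\circ(S);\Q)$ has dimension $2^{\aleph_0}$.
\end{thmA}

\begin{remarks}
(i) Every $3$-manifold is smoothable. We do not settle dimension $4$, nor the case of non-smoothable manifolds.

(ii) The closest precedents concern the first homology. Burago--Ivanov--Polterovich \cite{BIP} and Tsuboi \cite{Ts} proved uniform perfectness for identity components of diffeomorphism groups of closed manifolds outside dimensions $2$ and $4$. Fukui--Rybicki--Yagasaki \cite{FRY} carried their methods over to large classes of open manifolds. Theorem~\ref{B} rests on the quasimorphisms of Bowden--Hensel--Webb \cite{BHW}. We use a sequence of them, as Domat \cite{Do} did for big mapping class groups.
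\end{remarks}

\subsection{From ends to products: a sketch}

Our starting point is an idea of Fournier-Facio, Monod and Nariman \cite{FMN}. To compute the bounded cohomology of $\Homeo(\R^n)$, they let it act on sequences of germs of spheres going to infinity, ordered by passage to subsequences. Finitely many sequences can always be interwoven, which makes this poset acyclic. The stabilizers are infinite products of compactly supported groups.

We replace the spheres by level sets of a proper function on $M$. Interweaving needs no structure at infinity, and it works equally well for compact families of sequences. It therefore decomposes the source and the target of $\iota_M$ in the same way. Theorem~\ref{A} is reduced to the following statement.

\begin{thmA}\label{C}
Let $n=3$ or $n\geq5$, and let $(W_i)_{i\in\N}$ be compact smooth $n$-manifolds. Let $G_i$ be the identity component of the group of compactly supported homeomorphisms of $\inte W_i$. Then $B(\prod_iG_i)^\delta\to B(\prod_iG_i)$ is acyclic.
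\end{thmA}

For one factor this is Thurston's theorem. Homology does not commute with infinite products, so Theorem~\ref{C} asserts in effect that Thurston's theorem holds with bounds independent of the manifold. It is analogous to Carlsson's theorem on the $K$-theory of products \cite{Ca}.

We first prove it when compact subsets can be displaced. We sample a path of homomorphisms at closely spaced times and place the samples on disjoint supports. Shifting by one step then hardly changes their product, as in Voiculescu's argument for quasidiagonality \cite{Vo}. The error lies in a group of infinitesimal homeomorphisms, and we show that this group is acyclic. Infinitesimal subgroups play a comparable role in Suslin's work on Lie groups \cite{Su}.

We reach the displaceable case by removing discs of dimension at most $n/2$. Resolutions of this kind were used by Nariman \cite{Na} for Thurston's theorem, and by Monod--Nariman \cite{MN} and Zhou \cite{Zh} for the bounded cohomology of transformation groups of spheres. The new difficulty is to make them survive infinite products. In codimension at least three we use the multiple disjunction theorem of Goodwillie--Klein \cite{GK}. That theorem excludes arcs in $3$-manifolds. For these we adapt the analysis of Brunnian links by Habiro \cite{Hab} and Miyazawa--Yasuhara \cite{MY}.

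\subsection{Back to compact manifolds}

Applied to $M\times\N$, Theorem~\ref{A} gives new information even when $M$ is closed.

\begin{corA}\label{D}
Let $M$ be as in Theorem~\ref{A}, and let $(E_k)_{k\in\N}$ be $M$-bundles over a closed oriented smooth manifold $X$. There is one closed oriented manifold $X'$ such that every $E_k$ is bordant to a flat bundle over $X'$. In particular, some closed connected oriented $4$-manifold carries flat oriented topological $S^3$-bundles of every Euler number.
\end{corA}

Ghys asked whether the Euler number of a flat $S^3$-bundle is bounded in terms of the base, and whether the Euler class is bounded; see \cite[\S1.3]{MN}. Monod and Nariman answered the second question negatively. Corollary~\ref{D} does the same for the first, where the base is fixed. It also answers Nariman's question whether the simplicial volume of $X'$ can be bounded independently of the bundle \cite[\S3.4]{NY}.

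Monod and Nariman proved that the bounded cohomology of $\Homeo_\circ(S^3)$ vanishes in degrees $2$, $3$ and $4$. We obtain all degrees and all $3$-manifolds.

\begin{corA}\label{E}
For every $3$-manifold $M$ and every $p>0$, we have $H^p_b(\Homeo_\circ(M);\R)=0$.
\end{corA}

\begin{outline}
Section~\ref{s:crit} states two criteria and collects our tools. Section~\ref{s:ver} deduces Theorems~\ref{C} and~\ref{A} from the criteria, which are proved in Section~\ref{s:proof}. Surfaces are treated in Section~\ref{s:surf}. Section~\ref{s:further} contains the corollaries and two questions.
\end{outline}

\section{Two criteria for acyclicity}\label{s:crit}

We work with simplicial groups. A \emph{$q$-family} on a manifold $U$ is a continuous map $g\colon\Delta^q\to\Homeo(U)$. Conditions such as ``compactly supported'' or ``trivial near $Z$'' are meant uniformly in the parameter. We place a vertex of $\Delta^q$ at the origin and set
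\[
(r_\lambda g)(\tau)=g(\lambda\tau),\qquad 0\leq\lambda\leq1 .
\]
Each $r_\lambda$ is a homomorphism. Let $G(U)$ be the identity component of the simplicial group of compactly supported families. In Theorem~\ref{C}, $G_i$ means $G(\inte W_i)$.

\begin{definition}
A simplicial group $G$ is \emph{Thurston} if $BG_0\to BG$ is acyclic, that is, if its homotopy fibre $G/G_0$ has the integral homology of a point.
\end{definition}

This depends only on the identity component of $G$. If $G$ is connected, then $BG$ is simply connected, and the condition says that $BG_0\to BG$ is an integral homology isomorphism. In general, a map is acyclic exactly when it is a homology isomorphism for all local systems on the target. Hence homotopy colimits of acyclic maps are acyclic.

\begin{theorem}\label{crit1}
Let $M$ be a smooth manifold. Suppose that $\prod_iG(\inte W_i)$ is Thurston for every sequence of compact smooth submanifolds $W_i\subset M$ of codimension zero. Then $\iota_M$ is acyclic.
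\end{theorem}

\begin{definition}
A manifold $U$ is \emph{displaceable} if for every compact $K\subset U$ there is $t\in G(U)_0$ such that the sets $t^jK$, $j\geq0$, are pairwise disjoint.
\end{definition}

\begin{theorem}\label{crit2}
If $(U_i)_{i\in\N}$ are displaceable smooth $n$-manifolds, then $\prod_iG(U_i)$ is Thurston.
\end{theorem}

\subsection{Tools from geometric topology}

Given a complete Riemannian metric on $U$ and a compact set $K$, call a homeomorphism \emph{$\eps$-small} if it moves points by at most $\eps$ and is supported in the closed $\eps$-neighbourhood of $K$. We use three standard results.

\begin{description}
\item[(IE)] \emph{Isotopy extension} \cite{EK}, \cite[Theorem 6.5]{Si}. Consider a family of open embeddings into $U$ of a neighbourhood of a compact set $K\subset U$. Suppose it is parametrized by a cube and is the inclusion at one parameter. Then it agrees near $K$ with a compactly supported family of homeomorphisms of $U$ that is the identity at that parameter.

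\item[(EK)] \emph{Cutting off} \cite[Theorem 5.1]{EK}. Let $A,B\subset U$ be closed and let $V$ be a neighbourhood of $A\cap B$. For every $\eps>0$ there are $\delta>0$ and a continuous map $g\mapsto g'$, from $\delta$-small homeomorphisms trivial on $V$ to $\eps$-small homeomorphisms, with $g'=g$ on $A$ and $g'=\mathrm{id}$ on $B$. Moreover, sufficiently small homeomorphisms are isotopic to the identity through $\eps$-small ones.

\item[(SM)] \emph{Smooth approximation} \cite[Essay I, Theorem 4.1]{KS}, \cite{Mu}. If $U$ is smooth of dimension $n\neq4$, then each $g\in G(U)_0$ is a uniform limit of diffeomorphisms supported in a fixed compact set. If $n=3$ and $g$ is a diffeomorphism near a closed set, they can be chosen equal to $g$ near that set.
\end{description}

\subsection{Resolutions}

Let $H$ be a group, and let $(H^J)$ be a decreasing family of subgroups indexed by a poset. The \emph{coset poset} consists of the pairs $(J,hH^J)$, with $(J,hH^J)\leq(J',hH^{J'})$ when $J\leq J'$. Its realization is the homotopy fibre of
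\begin{equation}\label{coset}
\hocolim_J BH^J\longrightarrow BH .
\end{equation}
Thus \eqref{coset} is a weak equivalence when the coset poset is contractible. We also need a comparison that does not assume contractibility.

\begin{lemma}\label{resolution}
Let a connected simplicial group $G$ act on a non-empty bisimplicial set $Y$, with $G_q$ acting on $Y_{\bullet,q}$. Suppose that:
\begin{enumerate}
\item $Y_{p,q}=G_q\cdot Y_{p,0}$ for all $p,q$;
\item the stabilizer $G^x\leq G$ of each $x\in Y_{p,0}$ is Thurston;
\item $|Y_{\bullet,0}|\to|Y|$ is a weak equivalence.
\end{enumerate}
Then $G$ is Thurston.
\end{lemma}

\begin{proof}
By (1), $Y_{p,\bullet}$ is the disjoint union of the $G/G^x$, where $x$ runs over representatives of the $G_0$-orbits in $Y_{p,0}$. The map of Borel constructions $Y_{p,0}/\!/G_0\to Y_{p,\bullet}/\!/G$ is therefore the disjoint union of the maps $BG^x_0\to BG^x$. These are acyclic by (2). Realizing in $p$, we see that $Y_{\bullet,0}/\!/G_0\to Y/\!/G$ is acyclic. By (3), this map is a homotopy pullback of $BG_0\to BG$, so the two maps have the same homotopy fibre.
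\end{proof}

\section{Verifying the criteria}\label{s:ver}

Fix $n=3$ or $n\geq5$, and put $m=\lfloor n/2\rfloor$. For $0\leq d\leq m+1$, let $\CC_d$ be the class of compact smooth $n$-manifolds $W$ such that $(W,\partial W)$ is $(d-1)$-connected. There is no condition for $d=0$. We make one exception: for $n=3$, the class $\CC_2$ consists by definition of the finite disjoint unions of handlebodies, orientable or not.

We prove Theorem~\ref{C} for sequences in $\CC_d$ by downward induction on $d$. The induction starts with a familiar observation; compare \cite{BIP}.

\begin{lemma}\label{displace}
If $W\in\CC_{m+1}$, then $U=\inte W$ is displaceable.
\end{lemma}

\begin{proof}
We first find a compact polyhedron $P\subset U$ with $2\dim P<n$, such that $G(U)_0$ moves any compact set into any neighbourhood of $P$. For a handlebody, take a spine.

For $n\geq5$, triangulate $W$. Let $P'$ be the union of $\partial W$ and the $m$-skeleton, and let $P$ be the complementary complex in the barycentric subdivision. It has dimension at most $n-m-1$. Given a compact $K\subset U$, choose an open collar disjoint from it. Since $(W,\partial W)$ is $m$-connected and $m\leq n-3$, Stallings' engulfing theorem \cite{St} gives a compactly supported isotopy of $U$ after which the collar contains $P'$. This isotopy moves $K$ off $P'$. We then push it towards $P$ along the join lines.

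By general position there are $\theta\in G(U)_0$ and a compact neighbourhood $V$ of $P$ with $\theta V\cap V=\emptyset$. Choose $c\in G(U)_0$ with $c(V\cup\theta V)\subset V$. Then $t=\theta c$ satisfies $t^jV\subset\theta V$ for all $j\geq1$, so the sets $t^jV$ are pairwise disjoint. Conjugates of $t$ displace all other compact sets.
\end{proof}

\subsection{Complexes of fat discs}

Let $d\leq m$ and $W\in\CC_d$. Then $W$ is built from a collar of $\partial W$ with handles of index at least $d$. For $n=3$ this follows by cancelling $0$-handles. For $n\geq5$ it is Wall's theorem \cite[Theorem 3]{Wa}, which applies because $d-1\leq n-4$.

Extend the $d$-handles $D^d\times D^{n-d}$ through the collar to $\partial W$. For a \emph{label} $s\in(0,1)$, let $C_s$ be the union of the discs $D^d\times\{(s,0,\dots,0)\}$, one in each handle. The exterior of $C_s$ is built from its boundary with handles of index greater than $d$.

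Write $G=G(\inte W)$, and let $G^s$ be the subgroup of families trivial near $C_s$. A coset $gG^s$ records a germ along $C_s$; in the language of \cite{MN,FMN}, it is a system of \emph{fat} discs. For a finite set $S$ of labels, define a simplicial set $E(S)$ by
\[
E(S)_q=\bigl\{(g_sG^s_q)_{s\in S}:\ \text{the sets $g_s(\tau)C_s$ are pairwise disjoint for each }\tau\in\Delta^q\bigr\}.
\]
By (IE), applied to the union of the discs and a collar, every component of $E(S)$ is the $G$-orbit of a vertex. In particular, $E(S)$ is a Kan complex. We set
\[
F(S)=\begin{cases}E(S)&\text{if }(n,d)\neq(3,1),\\
\text{the component of }(G^s)_{s\in S}&\text{if }(n,d)=(3,1).\end{cases}
\]
Forgetting labels makes $F$ a contravariant functor. Define a bisimplicial set $Y=Y(W)$ by
\begin{equation}\label{Y}
Y_{p,q}=\coprod_{(s_0,\dots,s_p)\in(0,1)^{p+1}}F(\{s_0,\dots,s_p\})_q .
\end{equation}

For fixed $q$, the elements of the sets $F(S)_q$ are the simplices of a simplicial complex $Y_q$. The simplicial set $Y_{\bullet,q}$ consists of the tuples of vertices spanning a simplex, and we identify it with $Y_q$. Accordingly, in a product of such complexes, a finite set of vertices spans a simplex when all its projections do.

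\begin{proposition}\label{step}
Let $d\leq m$.
\begin{enumerate}
\item[(a)] For $W\in\CC_d$ and $S\neq\emptyset$, the complement in $\inte W$ of the discs of any $x\in F(S)_0$ is homeomorphic to the interior of a member of $\CC_{d+1}$.
\item[(b)] For any sequence $(W_i)$ in $\CC_d$, the map $|\prod_iY(W_i)_0|\to|\prod_iY(W_i)|$ is a weak equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{C} and \ref{A}]
For sequences in $\CC_{m+1}$, Theorem~\ref{C} follows from Lemma~\ref{displace} and Theorem~\ref{crit2}. Suppose it holds for $\CC_{d+1}$, and let $(W_i)$ be a sequence in $\CC_d$. The group $\prod_iG(\inte W_i)$ acts on $\prod_iY(W_i)$. The identity component of each stabilizer is $\prod_iG(U_i)$, where the $U_i$ are complements as in (a). So the stabilizers are Thurston, and Lemma~\ref{resolution} applies by (b). The case $d=0$ is Theorem~\ref{C}. Theorem~\ref{A} now follows from Theorem~\ref{crit1}.
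\end{proof}

It remains to prove Proposition~\ref{step}. Recall that simplicial maps $\varphi,\varphi'$ are \emph{contiguous} if $\varphi(\sigma)\cup\varphi'(\sigma)$ is a simplex for every simplex $\sigma$. Contiguous maps on a complex $D$ extend to the standard triangulation of $D\times[0,1]$.

\begin{lemma}\label{perturb}
Every simplicial map $\varphi\colon D\to Y_0$ from a finite complex is contiguous to a map $\varphi'$ such that the vertices $\varphi'(v)$ have distinct labels, are represented by diffeomorphisms, and have their discs in general position.
\end{lemma}

\begin{proof}
Write $\varphi(v)=g_vG_0^{s_v}$. Choose distinct new labels $s'_v$ close to $s_v$. The vertices $g_vG_0^{s'_v}$ are close parallel copies of the old ones, so they define a contiguous map. By (SM), (EK) and transversality, a small isotopy of each $g_v$ makes the new vertices smooth and generic. The finitely many disjointness conditions persist during these isotopies. Since $F(S)$ is a union of components of $E(S)$, contiguity persists too.
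\end{proof}

\subsection{Codimension at least three}

In this subsection $(n,d)\neq(3,1)$, so that $n-d\geq3$.

\begin{lemma}\label{matching}
For $S\neq\emptyset$, the map $F(S)\to\holim_{T\subsetneq S}F(T)$ is surjective on $\pi_0$. Every component of $F(S)$ contains a smooth tuple, each member of which is smoothly isotopic to the corresponding $C_s$.
\end{lemma}

\begin{proof}
Let $E^{\mathrm{top}}(S)$ and $E^\sm(S)$ be the simplicial sets of germs along $\bigcup_{s\in S}C_s$ of topological, respectively smooth, codimension zero embeddings in $W$ that are standard near $\partial W$. By (IE), $F(S)$ is the part of $E^{\mathrm{top}}(S)$ whose restriction to each $C_s$ is isotopic to the inclusion. Define $F^\sm(S)\subset E^\sm(S)$ likewise.

Since $n\neq4$, smoothing theory gives a homotopy fibre sequence
\[
E^\sm(S)\longrightarrow E^{\mathrm{top}}(S)\longrightarrow\mathrm{Sm}(S);
\]
see \cite[Essays II and V]{KS} and \cite{BL}. Here $\mathrm{Sm}(S)$ is the space of germs of smooth structures along $\bigcup_sC_s$ that are standard near the boundary, and the second map pulls back the structure of $W$. The $C_s$ are disjoint, so $\mathrm{Sm}(S)=\prod_s\mathrm{Sm}(\{s\})$. It follows that the maps
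\[
F^\sm(S)\to\prod_{s\in S}F^\sm(\{s\})\qquad\text{and}\qquad F(S)\to\prod_{s\in S}F(\{s\})
\]
have the same homotopy fibre $\Phi(S)$, naturally in $S$. Both targets are connected, which proves the second assertion.

For $|S|\leq2$ the first assertion holds because the homotopy limit is connected and $F(S)$ is non-empty. Let $|S|\geq3$. Taking homotopy fibres over the connected products above, we see that the assertions for $F$, for $\Phi$ and for $F^\sm$ are equivalent. The theorem of Goodwillie and Klein \cite[Theorem B]{GK}, applied to thin handles around the $C_s$, says that $E^\sm(S)\to\holim_{T\subsetneq S}E^\sm(T)$ is $k$-connected for
\[
k=3-n+|S|(n-d-2)\geq2n-3d-3\geq0 .
\]
So this map is surjective on $\pi_0$. Restricting to components gives the same for $F^\sm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step} for $(n,d)\neq(3,1)$]
(a) By Lemma~\ref{matching}, we may assume that $x$ is smooth and that one of its members is $C_s$. Let $Q_0$ be the exterior of $C_s$, so that $(Q_0,\partial Q_0)$ is $d$-connected. Let $Q\subset Q_0$ be the exterior of all the discs. Let $A$ be the union of $\partial Q_0$ and the tubular neighbourhoods of the remaining discs, so that $Q_0=Q\cup_{\partial Q}A$.

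Up to homotopy, $A$ is obtained from $\partial Q_0$ by attaching $d$-cells. Hence $(Q_0,A)$ is $d$-connected. The inclusions $Q\subset Q_0$ and $\partial Q\subset A$ attach cells of dimension $n-d\geq3$, so they are equivalences on fundamental groupoids. Excision in the universal covers and the Hurewicz theorem now show that $(Q,\partial Q)$ is $d$-connected.

\medskip
(b) We show that both sides are contractible.

Let $\varphi'\colon D\to Y(W)_0$ be as in Lemma~\ref{perturb}, and choose a new label $s$. We claim that $C_s$ can be isotoped off all the discs of $\varphi'$. If $2d<n$, this is general position. If $2d=n$, then $d\geq3$. Each disc of $\varphi'$ is homotopic relative to its boundary to a disc missing $C_s$. Its intersections with each component of $C_s$ therefore cancel in pairs over the group ring of the fundamental group. The Whitney discs can be chosen away from all the other $d$-discs, so the Whitney trick proves the claim. Thus $\varphi'$ extends over the cone on $D$.

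Now let $D$ be a finite subcomplex of $\prod_iY(W_i)_0$, and apply this to every projection. The inclusion of $D$ is contiguous to a map that extends over the cone. So the left-hand side is contractible.

For the right-hand side, replace $F$ by a weakly equivalent functor $F'$ with $F'(\emptyset)=*$ for which all maps
\[
F'(S)\longrightarrow\lim_{T\subsetneq S}F'(T)
\]
are Kan fibrations. This is done by induction on $|S|$, and the limits are then homotopy limits. By Lemma~\ref{matching} these fibrations are surjective on $\pi_0$, hence in every simplicial degree. Define $Y'$ from $F'$ by \eqref{Y}. Products preserve weak equivalences of Kan complexes, so it suffices to show that $\prod_iY'(W_i)_{\bullet,q}$ is contractible for each $q$.

Consider a map from a finite simplicial set $A$ to $Y'(W)_{\bullet,q}$. It involves finitely many elements $x\in F'(S)_q$, among which we count the element for $S=\emptyset$. Choose a label $w$ that does not occur. By induction on $|S|$, surjectivity provides $x^+\in F'(S\cup\{w\})_q$ restricting to $x$ on $S$ and to $(x|_T)^+$ on $T\cup\{w\}$ for all $T\subsetneq S$. These elements extend the map over the cone on $A$. This extension property passes to products, and it implies contractibility.
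\end{proof}

\subsection{Arcs in dimension three}

Now let $(n,d)=(3,1)$. Here $Y_0$ need not be contractible, but we will find cone points for collapsible complexes.

A \emph{tangle} in a $3$-manifold is a finite union of disjoint, neatly embedded, framed smooth arcs. Each arc has one of the colours $1,\dots,b$, and $\Lambda\setminus j$ denotes the tangle $\Lambda$ with colour $j$ deleted. Isotopies are stationary near the boundary. A tangle is \emph{trivial} if its arcs are parallel into the boundary along disjoint discs.

A \emph{$k$-move} takes place in an interior ball $B$ that meets only colours $1,\dots,k$. It replaces a trivial tangle in $B$ by another trivial tangle with the same ends. We require that the two become isotopic in $B$ when any one of the colours $1,\dots,k$ is deleted. The next lemma is a version for tangles of a theorem of Habiro \cite{Hab} and Miyazawa--Yasuhara \cite{MY}.

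\begin{lemma}\label{brunnian}
Let $\Lambda^0$ be a trivial tangle with $b\geq2$ colours. Let $\Lambda$ be a tangle such that $\Lambda\setminus j$ is isotopic to $\Lambda^0\setminus j$ for every $j$. Then $b$-moves in disjoint balls turn $\Lambda$ into a tangle isotopic to $\Lambda^0$.
\end{lemma}

\begin{proof}
Fix the discs of $\Lambda^0$. A \emph{thin copy} of colour $j$ is obtained by pushing its arcs along their discs close to the boundary. We make two observations.

First, suppose that colour $j$ of $\Lambda$ coincides with that of $\Lambda^0$. Replacing it by a sufficiently thin copy gives a tangle isotopic to $\Lambda^0$, because the isotopy from $\Lambda\setminus j$ to $\Lambda^0\setminus j$ is stationary on a collar.

Second, suppose that a graph punctures the discs of colour $j$ transversely. Join the punctures to a thin copy by disjoint paths in the discs. In the complement of the graph, colour $j$ is then isotopic to its thin copy with one finger along each path. The tip of each finger encircles an edge of the graph.

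We prove the conclusion with $k$-moves by induction on $k=2,\dots,b$. For $k=2$, arrange by an isotopy that $\Lambda\setminus2=\Lambda^0\setminus2$. The discs of colour $1$ are then punctured only by colour $2$. Retracting the fingers amounts to crossing changes between colours $1$ and $2$ in disjoint balls. These are $2$-moves, and the first observation applies.

Suppose the conclusion holds for some $k<b$. After an isotopy, $\Lambda$ is obtained from $\Lambda^0$ by $k$-moves in disjoint balls $B$. Since $\Lambda^0\cap B$ is trivial, we may take $B$ to be a thin neighbourhood of a tree that meets $\Lambda^0$ only at its leaves. Apply the second observation to these trees and colour $k+1$. This presents colour $k+1$ as a thin copy with fingers, whose tips follow disjoint meridians of the edges just outside the balls. Let $\Lambda'$ be $\Lambda$ with these fingers retracted. By the first observation, $\Lambda'$ is isotopic to $\Lambda^0$.

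Enlarge each $B$ by a collar and by neighbourhoods of the fingers that encircle it, including their feet. This gives disjoint balls $B'$, outside which $\Lambda$ and $\Lambda'$ agree. Both tangles in $B'$ consist of the trivial tangle $\Lambda\cap B$, extended across the collar, together with arcs parallel within the collar to disjoint arcs of $\partial B'$. Both are therefore trivial.

The two tangles in $B'$ coincide if colour $k+1$ is deleted. If a colour $j\leq k$ is deleted, an isotopy in $B$ turns the contents of $B$ into those of $\Lambda^0\setminus j$. The meridian discs of the edges then miss the tangle, so we can retract the fingers and undo the isotopy in $B$. Thus $\Lambda$ and $\Lambda'$ differ by $(k+1)$-moves.
\end{proof}

\begin{lemma}\label{cone}
Let $D$ be a finite collapsible complex, and let $\varphi'\colon D\to Y_0$ be as in Lemma~\ref{perturb}. Then $\varphi'$ extends over the cone on $D$.
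\end{lemma}

\begin{proof}
We identify $D$ with its image. Its vertices define pairwise disjoint tangles, framed by their germs. By uniqueness of tubular neighbourhoods, whether a set of disjoint smooth vertices spans a simplex depends only on the isotopy class of their union, as a framed tangle coloured by the labels.

Build $D$ from a vertex by elementary expansions. At each stage $D'$ we find a smooth vertex $c$, with a new label and disjoint from all vertices of $D$, such that $\rho\cup\{c\}$ is a simplex for every $\rho\in D'$. At the start we take a close parallel copy of the initial vertex.

Suppose the next expansion adds a simplex $\sigma=\tau\cup\{v\}$ and its free face $\tau$. After translating by a diffeomorphism in $G_0$, we may assume that $v$ is the standard vertex with some label $s_0$. Let $W'$ be the exterior of a thin tube around $C_{s_0}$. Let $\Lambda\subset W'$ be the tangle of $\tau\cup\{c\}$, and let $\Lambda^0$ be the union of the $C_s$ with the same labels. The arcs of $\Lambda^0$ are parallel to the tube, so $\Lambda^0$ is trivial in $W'$.

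Delete one vertex from $\tau\cup\{c\}$. The remaining vertices span a simplex together with $v$: it is either $\sigma$, or the union of $c$ with a simplex of $D'$. By the definition of $F$ and by (SM), the corresponding part of $\Lambda$ is the image of that of $\Lambda^0$ under a diffeomorphism trivial near $\partial W\cup C_{s_0}$. If the tube was chosen thin enough, these finitely many diffeomorphisms are trivial near $\partial W'$. They fix thin copies, so they preserve the isotopy class of every trivial tangle in $W'$. The hypothesis of Lemma~\ref{brunnian} therefore holds.

The balls given by that lemma can be shrunk to neighbourhoods of trees by isotopies preserving $\Lambda$. By general position we may assume that they miss all vertices of $D$ outside $\tau$. Each move is an isotopy once $c$ is deleted. After composing it with an isotopy of its ball, we may thus assume that it changes only $c$. Let $c'$ be the result.

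The tangle of $\tau\cup\{c'\}$ is isotopic to $\Lambda^0$ in $W'$, so $\sigma\cup\{c'\}$ is a simplex. A simplex $\rho\in D'$ omits some vertex of $\tau$. The moves therefore change the tangle of $\rho\cup\{c\}$ only by an isotopy, and $\rho\cup\{c'\}$ is still a simplex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step} for $(n,d)=(3,1)$]
(a) We may assume that $x$ is standard. Dually, $W$ is a union of handlebodies with $2$-handles attached, and the $C_s$ are their cocores. Removing $k\geq1$ parallel cocores from a $2$-handle leaves a collar and $k-1$ one-handles. So the exterior is a union of handlebodies.

\medskip
(b) Write $Y^i=Y(W_i)$. We show that the right, bottom and left maps are weak equivalences in the square
\[
\begin{array}{ccc}
|\prod_iY^i_0|&\longrightarrow&|\prod_iY^i|\\[2pt]
\downarrow&&\downarrow\\[2pt]
\prod_i|Y^i_0|&\longrightarrow&\prod_i|Y^i| .
\end{array}
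\]

\emph{The right map.} The group of homeomorphisms of a handlebody fixing the boundary pointwise is contractible \cite{Hat}. By (a), the orbit map $G\to F(S)$ is a weak equivalence of Kan complexes for $S\neq\emptyset$. The tuples of labels form a contractible simplicial set, and so do the tuples of sequences of labels. The right map is thereby identified with $|\prod_iG(\inte W_i)|\to\prod_i|G(\inte W_i)|$. This is a weak equivalence because simplicial groups are Kan complexes.

\emph{The bottom map.} It suffices to show that $Y_0\to Y_q$ is a weak equivalence for each $W$ and each $q$. The maps $r_\lambda$ act simplicially on $Y_q$, and $r_0$ is a retraction onto $Y_0$. Let $\varphi$ be the inclusion of a finite subcomplex of $Y_q$. Let $\varphi'$ be obtained by passing to close parallel copies with new labels.

By compactness, $r_\lambda\varphi$ and $r_{\lambda'}\varphi'$ are contiguous whenever $|\lambda-\lambda'|$ is small enough. Indeed, the relevant arcs are disjoint at every parameter, and the tuple lies in the standard component at the parameter $0$. Hence $\varphi=r_1\varphi$ is homotopic to $r_0\varphi$. So the retraction $r_0$ is a weak equivalence.

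\emph{The left map.} Let $L$ be a triangulated PL sphere with a simplicial map to $\prod_iY^i_0$. Suppose that each projection is given a continuous extension $\psi_i$ over the cone on $L$. We must find an extension into $|\prod_iY^i_0|$ whose projections are homotopic to the $\psi_i$ relative to $L$.

By relative simplicial approximation \cite{Ze1}, we may take $\psi_i$ to be simplicial on a stellar subdivision $D_i$ of the cone that leaves $L$ unchanged. Stellar subdivision preserves collapsibility \cite[Chapter III]{Ze2}. By Lemmas~\ref{perturb} and~\ref{cone}, $\psi_i$ extends simplicially from $D_i\times\{0\}$ to the contractible complex
\[
(D_i\times[0,1])\cup\mathrm{Cone}(D_i\times\{1\}).
\]
Its restriction to the ball $(L\times[0,1])\cup\mathrm{Cone}(L\times\{1\})$ is homotopic to $\psi_i$ relative to $L$. Using one ordering of the vertices of $L$ for all $i$, we get a triangulation of this ball that is independent of $i$. The restrictions therefore define the required map to the product.
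\end{proof}

\section{Proof of the criteria}\label{s:proof}

\subsection{Interweaving sequences of hypersurfaces}

\begin{proof}[Proof of Theorem \ref{crit1}]
Choose a proper smooth function $f\colon M\to[0,\infty)$ for which all positive integers are regular values. Put $\Sigma_j=f^{-1}(j)$. Let $H$ be the identity component of the simplicial group of all families on $M$. For an infinite set $J$ of positive integers, let $H^J\leq H$ consist of the families trivial near $\bigcup_{j\in J}\Sigma_j$. These hypersurfaces cut $M$ into compact pieces $W_i$, and the identity component of $H^J$ is $\prod_iG(\inte W_i)$. By hypothesis,
\[
\hocolim_JBH^J_0\longrightarrow\hocolim_JBH^J
\]
is acyclic. To identify this map with $BH_0\to BH$, it suffices by \eqref{coset} to show that the coset poset $\mathcal X_q$ of $(H^J_q)_J$ is contractible for each $q$.

An element of $\mathcal X_q$ is a sequence of $q$-families of fat hypersurfaces, and the order is passage to subsequences. We verify the $\mathbf W$ property of \cite{FMN}. Take a finite subposet with minimal elements $x_a=(J_a,g_aH_q^{J_a})$, for $1\leq a\leq k$. Choose homotopies from the identity to the families $g_a$. The track of $\Sigma_j$ under the $a$-th homotopy is compact. Since the parameter space is compact, these tracks leave every compact set as $j\to\infty$.

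Running cyclically through the indices $a$, we can therefore choose disjoint infinite subsets $J'_a\subset J_a$ whose tracks have pairwise disjoint, locally finite open neighbourhoods. Apply (IE) inside each neighbourhood and multiply the results. We obtain $h\in H_q$ that agrees with $g_a$ near $\Sigma_j$ for all $a$ and all $j\in J'_a$.

For $\emptyset\neq I\subset\{1,\dots,k\}$, let $y_I\in\mathcal X_q$ be defined by $h$ and the set $\bigcup_{a\in I}J'_a$. For $x$ in the subposet, put $I(x)=\{a:x_a\leq x\}$. The map $x\mapsto y_{I(x)}$ preserves the order, and
\[
x\ \geq\ y_{I(x)}\ \leq\ y_{\{1,\dots,k\}} .
\]
So the inclusion of the subposet is null-homotopic, as required.
\end{proof}

\subsection{Infinitesimal homeomorphisms}

Fix $q\geq0$, complete Riemannian $n$-manifolds $U_i$, and compact sets $K_i\subset U_i$. Let
\[
L=\prod_{i\in\N}\prod_{j\geq0}G(U_i)_q .
\]
A \emph{gauge} is a sequence $\eps=(\eps_i)$ of positive numbers. An element $g\in L$ is \emph{$\eps$-small} if every $g_{i,j}(\tau)$ is $\eps_i$-small with respect to $K_i$.

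Let $L^\infty$ be the group of germs at infinity of sequences $(g_\nu)_{\nu\in\N}$ in $L$. Given gauges $\eps^1,\eps^2,\dots$ with $\eps^{m+1}\leq\eps^m/2$, define the subgroup
\[
N=\{(g_\nu)\in L^\infty:\ \text{for each $m$, $g_\nu$ is $\eps^m$-small for all large }\nu\}.
\]

\begin{proposition}\label{small}
If each $\eps^{m+1}$ is small enough in terms of $m$ and $\eps^m$, then $N$ is acyclic.
\end{proposition}

\begin{proof}
\emph{Step 1: walls.} Given $\eps^m$, choose smooth triangulations of the $U_i$ whose vertex stars have diameter less than $\eps^m_i/2$. We take them to be barycentric subdivisions, so that the vertices are coloured by $0,\dots,n$. Let $x_c$ be the barycentric coordinate of colour $c$, and put $y_c=x_c/\max_{c'}x_{c'}$. This defines maps
\[
y^m=(y_0,\dots,y_n)\colon U_i\longrightarrow[0,1]^{n+1}.
\]
For a non-empty finite set $S\subset(0,1)$, let $Z_{c,S}$ be the subset $\{y_c\in S\}$ of the cube. For $\mathbf S=(S_0,\dots,S_n)$, let $Z(\mathbf S)=\bigcup_cZ_{c,S_c}$. The components of $U_i\setminus(y^m)^{-1}Z(\mathbf S)$ are called \emph{chambers}.

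Each chamber is an open ball contained in a vertex star. To see this, choose a component $J_c$ of $[0,1]\setminus S_c$ for every $c$, and let $A=\{c:0\notin J_c\}$. No $J_c$ contains both $0$ and $1$. The preimage of $\prod_cJ_c$, if non-empty, has one piece in the open star of each simplex $\sigma$ with colour set $A$. This piece is the product of
\[
\Bigl\{y\in\prod_{c\in A}J_c:\ \max_cy_c=1\Bigr\}\cong\R^{\dim\sigma}
\]
with an open cone on the link of $\sigma$. So it is homeomorphic to $\R^n$.

\medskip
\emph{Step 2: the next gauge.} Enumerate the triples $(A,B,V)$ of finite unions of closed rational boxes in the cube such that $V$ is a neighbourhood of $A\cap B$. Put $\eta^{m,0}=\eps^m/2$. By (EK), choose gauges $\eta^{m,k+1}\leq\eta^{m,k}/2$ such that the following holds for each of the first $k$ triples. If $g$ is $\eta^{m,k+1}$-small and trivial on $(y^m)^{-1}V$, then some $\eta^{m,k}$-small $g'$ equals $g$ on $(y^m)^{-1}A$ and is trivial on $(y^m)^{-1}B$. Our requirement on the gauges is
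\[
\eps^{m+1}\leq\eta^{m,m}.
\]

\medskip
\emph{Step 3: cutting.} Let $H\leq N$ be finitely generated. We show that $H\to N$ vanishes on reduced homology. Choose $m(\nu)\to\infty$ so slowly that the $\nu$-th terms of the generators are $\eps^{m(\nu)+1}$-small for large $\nu$. Let $N'$ be the group of germs such that, for each $k$, the term $g_\nu$ is $\eta^{m(\nu),k}$-small for all large $\nu$. Then $H\leq N'\leq N$.

Let $Z$ be a compact subset of the cube. Two germs \emph{agree near $Z$} if, for some neighbourhood $V$ of $Z$, their terms agree on $(y^{m(\nu)})^{-1}V$ for all large $\nu$. Let $N'_Z\leq N'$ consist of the germs trivial near $Z$. Applying Step 2 with $k=k(\nu)$ tending slowly to infinity, we obtain:
\begin{quote}
$(*)$ If $A,B$ are compact and $g\in N'_{A\cap B}$, then some $g'\in N'_B$ agrees with $g$ near $A$.
\end{quote}

For any $Z$, $c$ and $S$, we claim that the natural map
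\[
N'_Z/N'_{Z\cup Z_{c,S}}\longrightarrow\prod_{s\in S}N'_Z/N'_{Z\cup Z_{c,\{s\}}}
\]
is bijective. Injectivity is clear. Given $g_s\in N'_Z$ for $s\in S$, choose disjoint open slabs around the walls $Z_{c,\{s\}}$. Apply $(*)$ to $g_s$, taking $A$ to be the wall and $B$ to be the union of $Z$ with the complement of the slab. The product of the resulting elements agrees with each $g_s$ near its wall, which proves the claim.

The coset poset of $(N'_{Z\cup Z_{c,S}})_S$ in $N'_Z$ is therefore the face poset of a join of infinitely many non-empty sets. It is contractible. Applying \eqref{coset} once for each colour gives
\begin{equation}\label{cut}
\hocolim_{\mathbf S}BN'_{Z(\mathbf S)}\ \simeq\ BN' .
\end{equation}

\medskip
\emph{Step 4: infinite repetition.} For given $\mathbf S$, $\nu$ and $i$, consider the finitely many chambers for $y^{m(\nu)}$ that meet the closed $\eps_i^{m(\nu)}/2$-neighbourhood of $K_i$. Let $P(\mathbf S)\leq L^\infty$ consist of the germs whose $(\nu,i,j)$-entries have compact support in these chambers. Such entries preserve each chamber, so they are $\eps_i^{m(\nu)}$-small. Hence
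\[
N'_{Z(\mathbf S)}\leq P(\mathbf S)\leq N ,
\]
and $P(\mathbf S)$ decreases as $\mathbf S$ increases.

The group of compactly supported $q$-families on $\R^n$ is binate, by Mather's infinite repetition \cite{Ma}. Explicitly, given a ball, choose a compactly supported $t$ whose iterates carry it to disjoint balls shrinking to a point. For families $g$ supported in the ball, $\psi(g)=\prod_{k\geq1}t^kgt^{-k}$ defines a homomorphism whose image commutes with all such families, and $t^{-1}\psi(g)t=g\psi(g)$. Products of binate groups are binate, and binate groups are acyclic; see \cite[\S2.1]{FMN}. The group $P(\mathbf S)$ is the directed colimit, over $\nu_0$, of such products taken over $\nu\geq\nu_0$. So it is acyclic.

The poset of all $\mathbf S$ is directed, so $\hocolim_{\mathbf S}BP(\mathbf S)$ is acyclic. By \eqref{cut}, the map $BN'\to BN$ factors through this space up to homotopy. Hence so does $BH\to BN$.
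\end{proof}

\subsection{An approximate swindle}

\begin{proof}[Proof of Theorem \ref{crit2}]
Put $\Pi=\prod_iG(U_i)$, a connected simplicial group. It suffices to show that the retraction $r_0\colon\Pi_q\to\Pi_0$ is injective on homology, for every $q$ and with coefficients in every prime field. For then each $B\Pi_0\to B\Pi_q$ is an integral homology isomorphism, and so is $B\Pi_0\to B\Pi$.

Suppose that $r_0$ is an isomorphism in degrees less than $p$, where $p\geq1$, and let $z\in H_p(\Pi_q)$ be in its kernel. The reduced diagonal of $z$ lies in $\bigoplus_{0<a<p}H_a\otimes H_{p-a}$, where $r_0\otimes r_0$ is injective. So $z$ is primitive. Homology commutes with directed unions, so $z$ comes from a primitive class $\bar z$ of a finitely generated subgroup $\Gamma\leq\Pi_q$. Consequently,
\begin{equation}\label{add}
(\alpha\cdot\beta)_*\bar z=\alpha_*\bar z+\beta_*\bar z
\end{equation}
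for the pointwise product of any homomorphisms $\alpha,\beta\colon\Gamma\to\Pi_q$ with commuting images.

Choose complete metrics on the $U_i$, and compact sets $K_i$ supporting the projections of $\Gamma$. Choose $t_i\in G(U_i)_0$ displacing the closed $1$-neighbourhood of $K_i$, and put $t=(t_i)$. Choose gauges as in Proposition~\ref{small}, starting from $\eps^1=1$. We impose one more condition: for each generator $\gamma$ of $\Gamma$, conjugation by any $\gamma_i(\tau)^{\pm1}$ takes $\eps_i^{m+1}$-small homeomorphisms to $\eps_i^m$-small ones. This is possible because $\Delta^q$ is compact.

Choose integers $\ell=\ell(\nu,i)$ so large that $\gamma_i(\lambda\tau)^{-1}\gamma_i(\lambda'\tau)$ is $\eps^\nu_i$-small for each generator $\gamma$, whenever $|\lambda-\lambda'|\leq1/\ell$. Define homomorphisms $\rho_\nu,\rho'_\nu\colon\Gamma\to L$ by
\[
\rho_\nu(\gamma)_{i,j}=r_{1-j/\ell}\,\gamma_i,\qquad\rho'_\nu(\gamma)_{i,j}=r_{1-(j+1)/\ell}\,\gamma_i\qquad(0\leq j<\ell),
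\]
with trivial entries for $j\geq\ell$. Let $\rho,\rho'\colon\Gamma\to L^\infty$ be their germs. By our choices, $\rho(\Gamma)$ normalizes $N$, and $\rho$ and $\rho'$ agree modulo $N$ in the group $E=N\rho(\Gamma)$. Since $N$ is acyclic, $E\to E/N$ is a homology isomorphism. Therefore $\rho_*\bar z=\rho'_*\bar z$ in $H_p(E)$.

On elements of $L$ supported in the $1$-neighbourhoods of the $K_i$, the formula
\[
\mu_\nu(g)=\Bigl(\prod_{0\leq j<\ell(\nu,i)}t_i^j\,g_{i,j}\,t_i^{-j}\Bigr)_{i}
\]
defines a homomorphism to $\Pi_q$. Together, the $\mu_\nu$ map $E$ to the group of germs of sequences in $\Pi_q$. That group is the directed colimit of the products $\prod_{\nu\geq\nu_0}\Pi_q$. So the images of $\bar z$ already agree in one of these products, and
\[
(\mu_\nu\rho_\nu)_*\bar z=(\mu_\nu\rho'_\nu)_*\bar z
\]
for some $\nu$. Fix this $\nu$, and put
\[
\Psi(\gamma)=\Bigl(\prod_{0<j<\ell}t_i^j\,(r_{1-j/\ell}\,\gamma_i)\,t_i^{-j}\Bigr)_i,\qquad u=\bigl(t_i^{\ell(\nu,i)}\bigr)_i .
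\]
Then
\[
\mu_\nu\rho_\nu(\gamma)=\gamma\cdot\Psi(\gamma),\qquad t\,\mu_\nu\rho'_\nu(\gamma)\,t^{-1}=\Psi(\gamma)\cdot u\,(r_0\gamma)\,u^{-1}.
\]
In both products the factors have disjoint supports. Inner automorphisms act trivially on homology, so \eqref{add} gives $z+\Psi_*\bar z=\Psi_*\bar z+(r_0)_*z$. Hence $z=0$.
\end{proof}

\section{Failure for surfaces of infinite type}\label{s:surf}

Let $T=\R^2/\Z^2$. The quotient $T/\{\pm1\}$ is a sphere with four branch points. We need a symmetric variant of the construction in \cite{BHW}.

\begin{lemma}\label{qm}
There are a homogeneous quasimorphism $\phi$ on $\Homeo_\circ(T)$ and an element $f$ with $\phi(f)\neq0$, such that:
\begin{enumerate}
\item $\phi$ vanishes on elements that fix an essential simple closed curve;
\item $f$ is the endpoint of the lift of an isotopy of $T/\{\pm1\}$ that starts at the identity and is trivial near the branch points.
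\end{enumerate}
\end{lemma}

\begin{proof}
The fine curve graph of $T$ has the essential simple closed curves as vertices, two being adjacent if they meet at most once. It is Gromov hyperbolic \cite{BHW}. An element of $\Homeo_\circ(T)$ acts hyperbolically on it if its rotation set has non-empty interior \cite[Theorem 1.3]{BHMMW}.

Let $w\colon\R\to\R$ be continuous, odd and $1$-periodic, vanishing near $\frac12\Z$, with $w(1/4)=1$. Let $g_1$ be the composite of the shears
\[
(x,y)\mapsto(x+w(y),y)\qquad\text{and}\qquad(x,y)\mapsto(x,y+w(x)).
\]
Scaling $w$ shows that $g_1$ satisfies (2). The points $(0,0)$, $(0,1/4)$ and $(1/4,0)$ have rotation vectors $(0,0)$, $(1,0)$ and $(0,1)$. Rotation sets are convex \cite{MZ}, so $g_1$ acts hyperbolically.

Taking isotopy classes gives a $1$-Lipschitz map to the Farey graph, invariant under $\Homeo_\circ(T)$. A quasi-axis of $g_1$ has bounded image under this map. Let $g_2$ be the conjugate of $g_1$ by a high power of a linear Anosov map. It also satisfies (2), and it has a quasi-axis with the same constants. The images of the two quasi-axes in the Farey graph are as far apart as we like. Thus no $\Homeo_\circ(T)$-translate of one quasi-axis comes within the fellow-travelling constant of the other.

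So $g_1$ and $g_2$ are independent and inequivalent in the sense of Bestvina--Fujiwara. Their construction \cite[Propositions 2 and 5]{BF} then gives a homogeneous quasimorphism that is non-zero on some $f\in\langle g_1,g_2\rangle$ and vanishes on elements with bounded orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $\pi_1(S)$ is finitely generated, then $S$ is the interior of a compact surface, and McDuff's theorem applies. Suppose it is not. Outside any compact set there are then compact connected $\pi_1$-injective subsurfaces of arbitrarily negative Euler characteristic. So $S$ contains a locally finite sequence of disjoint $\pi_1$-injective four-holed spheres $Q_i$.

Let $Q\subset T/\{\pm1\}$ be the complement of four small discs around the branch points, with the isotopy of Lemma~\ref{qm} supported in $\inte Q$. The cover of $S$ corresponding to $\pi_1(Q_i)$ is a four-punctured sphere, with a lift of $Q_i$ as a compact core. Identify it with the complement of the branch points in $T/\{\pm1\}$, so that the core becomes $Q$. This transports the isotopy to $Q_i$; let $f_i\in\Homeo_\circ(S)$ be its endpoint. It also exhibits $T$ minus four points as a cover of $S$.

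Lifting isotopies to this cover and filling in the punctures defines a homomorphism
\[
\lambda_i\colon\Homeo_\circ(S)\longrightarrow\Homeo_\circ(T).
\]
It is well defined because $\pi_1(S)$ has trivial centre. The defects of the quasimorphisms $\phi\circ\lambda_i$ are bounded by that of $\phi$. Hence $g\mapsto(\phi(\lambda_ig))_i$ is a homomorphism from $\Homeo_\circ(S)$ to $\R^\N/\ell^\infty$.

For $k\in\Z^\N$, let $g=\prod_if_i^{k_i}\in\Homeo_\circ(S)$. Then $\lambda_i(g)=f^{k_i}u_i$, where $u_i$ is supported in the preimages of the four discs. The element $u_i$ commutes with $f$ and fixes an essential curve. Homogeneous quasimorphisms are additive on commuting elements, so $\phi(\lambda_ig)=k_i\phi(f)$.

The sequences $(\lfloor i^\alpha\rfloor)_i$, for $\alpha>0$, are linearly independent modulo $\ell^\infty$. The group has cardinality $2^{\aleph_0}$, so its first rational homology has exactly that dimension. Since $B\Homeo_\circ(S)$ is simply connected, $\iota_S$ is not acyclic.
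\end{proof}

\section{Further results and questions}\label{s:further}

\subsection{Results}

The groups $\Homeo(M)^\N$ and $\Homeo(M\times\N)$ have the same identity path component. So $\Homeo(M)^\N$ is Thurston whenever $M$ is as in Theorem~\ref{A}.

\begin{proof}[Proof of Corollary \ref{D}]
The map $B(\Homeo(M)^\N)\to(B\Homeo(M))^\N$ is a weak equivalence. The bundles $E_k$ are therefore classified by a single map $X\to B(\Homeo(M)^\N)$. A homology isomorphism induces an isomorphism on oriented bordism. So this map is bordant to one that factors as
\[
X'\longrightarrow B(\Homeo(M)^\N)^\delta\longrightarrow B(\Homeo(M)^\N).
\]
Projecting to the factors gives the flat bundles and the bordisms.

For the last assertion, apply this argument with $\Homeo_\circ(S^3)$ to the pullbacks of the Hopf bundle $S^7\to S^4$ by self-maps of $S^4$ of every degree. The Euler number is a bordism invariant, and $X'$ can be made connected by connected sums.
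\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Let $H$ be the simplicial group of families in $\Homeo_\circ(M)$, and put $X=H/H_0$. The simplicial set $X^\N$ is acyclic.

We claim that for all $p$ and $a$ there is $b$ such that every reduced integral $p$-cycle of $X$ of $\ell^1$-norm at most $a$ bounds an integral chain of norm at most $b$. Otherwise, take such cycles $z_k$ with filling norms tending to infinity, and write them as signed sums of simplices. On a subsequence, they have the same number of terms, the same signs, and the same pattern of coincidences among faces. They are then the projections of one cycle in $X^\N$. A filling of that cycle projects to fillings of bounded norm, a contradiction.

Define a contraction $h$ of the augmented chain complex of $X$ inductively, by letting $h(\sigma)$ be a smallest filling of $\sigma-h(\partial\sigma)$. By the claim, $h$ is bounded in each degree. So the bounded simplicial cohomology of $X$ vanishes in positive degrees.

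The simplicial set $H$ is a connected Kan complex with abelian fundamental group, so it is boundedly acyclic by Gromov's mapping theorem \cite{Iv}. A group acting freely on a connected boundedly acyclic semisimplicial set has the bounded cohomology of the quotient \cite[Theorem 3.3]{MN}. Hence $H^p_b(H_0;\R)\cong H^p_b(X;\R)=0$ for $p>0$.
\end{proof}

\subsection{Questions}

Theorems~\ref{crit1} and~\ref{crit2} hold in every dimension. In dimension four, the reduction to the displaceable case would have to remove $2$-discs. For these the Whitney trick is unavailable, and the estimate in Lemma~\ref{matching} falls short by one.

\begin{question}
Is $\iota_M$ acyclic for every $4$-manifold? Is it acyclic for every non-smoothable manifold of higher dimension?
\end{question}

For diffeomorphism groups, McDuff \cite{McD} computes the homology of the corresponding homotopy fibre in terms of a space of sections. Proposition~\ref{small} uses infinite repetition, which has no direct smooth counterpart.

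\begin{question}
Does McDuff's theorem for diffeomorphism groups hold with no hypothesis on the ends, in the dimensions of Theorem~\ref{A}?
\end{question}

\end{document}
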